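\documentclass{article}

\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\usepackage{enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qdim}{\operatorname{qdim}}
\newcommand{\vac}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eop}{\hspace*{\fill} $\Box$}

\theoremstyle{break}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{center}
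{\Large \bf Positivity of twisted modules and orbifolds of \\[2mm]
holomorphic vertex operator algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{10mm}
\noindent
We prove that the twisted modules of a simple, rational, $C_2$-cofinite vertex operator algebra lie strictly above the smallest conformal weight of an untwisted module. For holomorphic vertex operator algebras this was conjectured by Möller. Consequently the cyclic orbifold theorem of van Ekeren, Möller and Scheithauer holds without its positivity hypothesis, and so does its analogue for arbitrary finite groups. The proof rests on an equidistribution theorem for automorphisms of simple vertex operator algebras which does not require rationality.
\vspace*{10mm}

\section{Introduction}

The orbifold construction produces a new holomorphic vertex operator algebra from a given one and a finite group of its symmetries. One passes to the fixed points and then adjoins invariant vectors of the twisted modules. Its prototype is the construction of the moonshine module from the Leech lattice \cite{FLM}.

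Call a vertex operator algebra strongly rational if it is simple, rational, $C_2$-cofinite, self-contragredient and of CFT-type. Let $V$ be strongly rational and holomorphic. For an automorphism $g$ of finite order $n$ we write $V(g)$ for the irreducible $g$-twisted module and $\rho(V(g))$ for its conformal weight. The main theorem of van Ekeren, Möller and Scheithauer \cite{EMS} states that for $G = \langle g \rangle$ the sum $\bigoplus_{i \in \Z_n} V(g^i)^G$ is again a strongly rational, holomorphic vertex operator algebra, provided that $g$ has type $0$ and
\[ \rho(V(g^i)) > 0 \quad \text{for all } i \neq 0 \bmod n \, . \]
The type measures a genuine obstruction. The inequalities are needed for the orbifold to be of CFT-type, and in applications they are checked case by case.

Since then the regularity of the fixed-point subalgebra, due to Miyamoto and Carnahan for solvable groups \cite{Mi}, \cite{CM}, has been extended to all finite groups by Riesen \cite{R}, building on work of McRae \cite{Mc3}. Positivity has remained a hypothesis, both in the orbifold construction and in the theory of quantum dimensions \cite{DJX}, \cite{DRX}. Möller conjectured that it always holds, and more generally that $\rho(V(g)) > \rho(V)$ for $g \neq 1$ whenever $V$ is holomorphic and $C_2$-cofinite, whether or not it is of CFT-type (\cite{Mo}, Conjectures 1.1 and 2.2). He proved the weak inequality $\rho(V(g)) \geq \rho(V)$ and verified the strict one for permutations of tensor factors and for a large class of automorphisms of lattice vertex algebras. To our knowledge this is the best result so far.

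We prove both conjectures and show that $V$ need not be holomorphic (Theorem \ref{gap}):

{\em Let $V$ be a simple, rational, $C_2$-cofinite vertex operator algebra and $\rho_{\min}(V)$ the smallest conformal weight of an irreducible $V$-module. Let $g \neq 1$ be an automorphism of $V$ of finite order. Then every irreducible $g$-twisted $V$-module $T$ satisfies $\re \rho(T) > \rho_{\min}(V)$.}

In the setting of \cite{EMS} this yields the optimal bound (Theorem \ref{sharp}):

{\em Let $V$ be strongly rational and holomorphic and $g$ an automorphism of order $n \geq 2$ and type $t \in \{1, \ldots, n\}$. Then $\rho(V(g)) \geq t/n^2$. Equality occurs for every $n$, every $t$ and every possible central charge.}

It also makes the orbifold construction unconditional (Theorems \ref{cyclic} and \ref{finite}):

{\em Let $V$ be strongly rational and holomorphic and $G$ a finite group of automorphisms of $V$ with trivial anomaly, for example a cyclic group generated by an element of type $0$. Then the centralisers $C_G(g)$ act on the modules $V(g)$ in such a way that the sum over the conjugacy classes
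\[ V^{\orb(G)} = \bigoplus_{[g]} V(g)^{C_G(g)} \]
is a strongly rational, holomorphic vertex operator algebra extending $V^G$.}

Here our contribution is the removal of the positivity hypothesis. The rest of the construction is due to \cite{EMS} in the cyclic case. In general it is the known categorical one \cite{Ki}, \cite{DS}, \cite{EG}, \cite{DNR}, and for non-solvable $G$ it relies on the preprint \cite{R}.

All of this is derived from the following statement, which holds for modules as well (Theorem \ref{equi}):

{\em Let $V$ be a simple vertex operator algebra whose character converges for $|q| < 1$ and let $g \neq 1$ be an automorphism of finite order. Then
\[ \lim_{q \to 1^-} \frac{\tr_V g \, q^{L_0}}{\tr_V q^{L_0}} = 0 \, . \]}

Dong, Jiao and Xu obtained this limit from modular invariance, assuming rationality and the positivity of the twisted modules (\cite{DJX}, Theorem 6.3). Möller observed that a counterexample of order $2$ to his conjecture would violate it (\cite{Mo}, Section 5). We prove the limit directly and then read the modular argument backwards.

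The idea is the following. Let $a$ be an eigenvector of $g$ with eigenvalue $\zeta \neq 1$. The modes of $a$ map the $\lambda$-eigenspace of $g$ to the $\zeta\lambda$-eigenspace. If some finite combination of them were injective, these spaces would have asymptotically the same size. We show that there is a vector $b$ such that the most singular term of $Y(a,z)b$ is the vacuum. Then we smear the fields of $a$ and $b$ with Laurent polynomials whose coefficients lie in an exterior algebra. These can be chosen such that all other terms of the operator product drop out of the commutator. We obtain operators $x,y$ with $[x,y] = \eta$ where $\eta$ is central. Although $\eta$ is nilpotent, its kernel is an arbitrarily small fraction of the whole space. The Heisenberg relation forces the same for $x$, and this is enough.

We briefly describe the contents. In Section 2 we construct the vector $b$ and in Section 3 the Laurent polynomials. The equidistribution theorem is proved in Section 4. In Section 5 we combine it with twisted modular invariance to bound the conformal weights. The last section contains the applications to orbifolds.

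\section{Leading terms of operator products}

In this section we show that in a simple vertex operator algebra every vector outside $\C\vac$ has an operator product whose leading term is the vacuum.

\vspace*{2mm}
Throughout, a vertex operator algebra $V = \bigoplus_{j \in \Z} V_j$ has finite-dimensional weight spaces which vanish for sufficiently negative $j$. Negative weights are allowed. Modules and twisted modules are ordinary, and automorphisms fix the conformal vector. We write $Y(a,z) = \sum_n a_n z^{-n-1}$ and, for homogeneous $a$,
\[ a(n) = a_{n + \wt(a) - 1} \, , \]
so that $a(n)$ lowers weights by $n$. For $a, v \in V$ and $z \in \C^*$ the vector $Y(a,z)v$ is a well-defined element of $\prod_j V_j$. Let $\pi$ be the projection from this product onto the finite-dimensional space $V_{\leq 0} = \bigoplus_{j \leq 0} V_j$.

\begin{prp} \label{dense}
Let $V$ be simple and $w \in V$ non-zero. Then the vectors $\pi Y(w,1)v$, $v \in V$, span $V_{\leq 0}$.
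\end{prp}
{\em Proof:}
Skew-symmetry gives $Y(w,1)v = e^{L_{-1}} Y(v,-1)w$. The operator $e^{L_{-1}}$ preserves $\ker \pi$ and induces a unipotent automorphism of the quotient $V_{\leq 0}$. It therefore suffices to show that the vectors $\pi Y(v,-1)w$ span $V_{\leq 0}$. Let $\ell$ be a linear form vanishing on all of them. The Laurent polynomials
\[ p_v(z) = \ell(\pi Y(v,z)w) \]
satisfy $p_v(-1) = 0$ and $p_v' = p_{L_{-1}v}$. Hence all derivatives of $p_v$ vanish at $-1$ and $p_v = 0$. This means that $\ell \circ \pi$ vanishes on the vectors $v_n w$. These span a non-zero submodule of $V$ (\cite{LL}, Proposition 4.5.6), which is $V$ by simplicity. Thus $\ell = 0$. \eop

\begin{thm} \label{partner}
Let $V$ be a simple vertex operator algebra and $a \in V \setminus \C\vac$ homogeneous. Then for every sufficiently large integer $N$ there is a homogeneous vector $b \in V$ with
\[ a_N b = \vac \quad \text{and} \quad a_i b = 0 \ \text{ for all } i > N \, . \]
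\end{thm}
{\em Proof:}
If $a_i u = 0$ for all $u \in V$ and $i \geq 0$, then $a_{-1}$ commutes with all modes. By Schur's lemma it is a scalar, so that $a = a_{-1}\vac \in \C\vac$. Hence there is a homogeneous vector $u$ and an integer $r \geq 0$ such that
\[ w = a_r u \neq 0 \quad \text{and} \quad a_i u = 0 \ \text{ for } i > r \, . \]
Let $v \in V_k$. For $h \in \Z$ put $b_h(v) = u(k-h)v \in V_h$. If $h$ is large, then $a(h-j)v = 0$ for all $j \leq 0$, and the commutator formula shows that the component of $\pi Y(a,1)b_h(v)$ in $V_j$ is
\[ a(h-j)u(k-h)v = \sum_{i=0}^r \binom{h-j+\wt(a)-1}{i} (a_i u)(k-j) v \, . \]
Only the binomial coefficients depend on $h$. Therefore
\[ \lim_{h \to \infty} \frac{r!}{h^r} \, \pi Y(a,1) b_h(v) = \sum_{j \leq 0} w(k-j)v = \pi Y(w,1)v \, . \]
By Proposition \ref{dense} there are homogeneous vectors $v^1, \ldots, v^l$ for which the limits form a basis of $V_{\leq 0}$. Being a basis is an open condition. So for all large $h$ the map
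\[ V_h \to V_{\leq 0} \, , \quad b \mapsto \pi Y(a,1)b = \sum_{j \leq 0} a(h-j)b \]
is surjective. A preimage $b$ of $\vac$ has the required properties with $N = h + \wt(a) - 1$. \eop\\[-2mm]

If $V$ is of CFT-type, the vanishing of the higher products is forced by the grading and the statement is known. It is used in this form in \cite{R}. The above argument is needed to cover negative weights.

\section{Nilpotent coefficients}

In this section we construct the Laurent polynomials with which the fields will be smeared, and we record a consequence of the Heisenberg relation. No vertex algebras are involved.

\begin{prp} \label{coeff}
Let $N$ be a positive odd integer and $\eps > 0$. Then there are a non-zero, finite-dimensional, commutative $\C$-algebra $R$ and $f, \tilde{f} \in R[z,z^{-1}]$ such that
\begin{enumerate}[i)]
\item $(\partial_z^i f) \tilde{f} = 0$ for $0 \leq i < N$,
\item multiplication by $\eta = \frac{1}{N!} \Res_z (\partial_z^N f) \tilde{f}$ on $R$ has a kernel of dimension at most $\eps \dim R$.
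\end{enumerate}
\end{prp}
{\em Proof:}
Let $k$ be a positive integer. For $j = 1, \ldots, k$ let $\Lambda_j$ be the exterior algebra on the $2N+2$ generators
\[ \alpha_{1j}, \ldots, \alpha_{Nj}, \ \beta_{1j}, \ldots, \beta_{Nj}, \ \gamma_j, \ \delta_j \, . \]
Let $\Lambda$ be the exterior algebra on all these generators together and $R$ its even part. Put $B = 3N+2$ and
\[ \theta_i = \sum_{j=1}^k \big( \alpha_{ij} z^{B^j} + \beta_{ij} z^{2B^j} \big) \, , \quad
   \gamma = \sum_{j=1}^k \gamma_j z^{B^j} \, , \quad
   \delta = \sum_{j=1}^k \delta_j z^{-(3N+1)B^j} \, . \]
These are odd elements of $\Lambda[z,z^{-1}]$. Since $N$ is odd,
\[ f = \theta_1 \cdots \theta_N \gamma \quad \text{and} \quad \tilde{f} = z^{N-1} \theta_1 \cdots \theta_N \delta \]
have coefficients in $R$.

Expand $\partial_z^i f$ by the Leibniz rule. A term in which one of $\theta_1, \ldots, \theta_N$ is not differentiated is annihilated by $\tilde{f}$, because odd elements have square zero. For $i < N$ all terms are of this kind, which proves i). For $i = N$ only $N! \, \theta_1' \cdots \theta_N' \gamma$ remains. Hence $\eta$ is the constant term of
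\[ (z\theta_1') \cdots (z\theta_N') \, \gamma \, \theta_1 \cdots \theta_N \, \delta \, . \]
A non-zero monomial in this product consists of distinct generators, exactly one of which is a $\delta_j$. Its degree in $z$ is
\[ \sum_{l=1}^k e_l B^l - (3N+1)B^j \, , \]
where $e_l$ counts the generators $\alpha_{il}$ and $\gamma_l$ in the monomial once and the generators $\beta_{il}$ twice. We have $0 \leq e_l \leq 3N+1 < B$. By the uniqueness of expansions in base $B$ the degree vanishes only if $e_j = 3N+1$ and $e_l = 0$ for $l \neq j$, that is, only for the product of all generators of $\Lambda_j$. Since
\[ (B^j \alpha_{ij} + 2B^j \beta_{ij})(\alpha_{ij} + \beta_{ij}) = -B^j \alpha_{ij}\beta_{ij} \]
this product occurs with coefficient $\pm B^{jN}$. Thus
\[ \eta = \eta_1 + \ldots + \eta_k \]
where $\eta_j$ is a non-zero element of top degree in $\Lambda_j$.

Identify $\Lambda$ with the vector space $\Lambda_1 \otimes \ldots \otimes \Lambda_k$. As $\eta_j$ is even, it acts on the $j$-th factor only, and there it has rank one and square zero. So it is the raising operator of an $\mathfrak{sl}_2$-module structure on $\Lambda_j$ with one summand of dimension $2$ and all other summands trivial. Then $\eta$ is the raising operator on the tensor product. The dimension of its kernel on $\Lambda$ is the number of irreducible summands, which is the sum of the multiplicities of the weights $0$ and $1$. These multiplicities are Fourier coefficients of the character
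\[ \dim \Lambda \cdot (1 - p + p \cos \vartheta)^k \, , \quad p = 2^{-2N-1} \, . \]
Using $\dim \Lambda = 2 \dim R$ we obtain
\[ \frac{\dim \ker (\eta|_R)}{\dim R} \leq \frac{4}{2\pi} \int_{-\pi}^{\pi} (1 - p + p \cos \vartheta)^k \, d\vartheta \, . \]
The right-hand side tends to $0$ as $k \to \infty$ by dominated convergence. Hence ii) holds for large $k$. \eop\\[-2mm]

The next result is a quantitative form of the familiar fact that creation operators act freely on vacuum vectors.

\begin{prp} \label{heis}
Let $x,y$ be endomorphisms of a complex vector space such that $\eta = [x,y]$ commutes with $x$ and $y$. Let $K$ be a finite-dimensional subspace of $\ker x$ and $J$ a positive integer. Then
\[ \dim (K + yK + \ldots + y^{J-1}K) \geq J \dim (\eta^J K) \, . \]
\end{prp}
{\em Proof:}
For $v \in K$ we have $x y^j v = j \eta y^{j-1} v$. It follows that $x^j y^j v = j! \, \eta^j v$ and $x^j y^i v = 0$ for $i < j$. Let $K'$ be a complement of $K \cap \ker \eta^J$ in $K$. Suppose $v_0 + y v_1 + \ldots + y^j v_j = 0$ with $v_i \in K'$ and $j < J$. Applying $x^j$ gives $\eta^j v_j = 0$, so that $v_j = 0$. By descending induction all $v_i$ vanish. Hence the sum contains a subspace of dimension $J \dim K' = J \dim (\eta^J K)$. \eop

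\section{Equidistribution}

In this section we show that suitable combinations of the modes of a field are almost injective. From this we deduce that the traces of non-trivial automorphisms are negligible compared with the character.

\vspace*{2mm}
Let $V$ be a simple vertex operator algebra and $M = \bigoplus_{m \geq 0} M_{\rho+m}$ a non-zero $V$-module. We write
\[ M(m) = M_\rho \oplus \ldots \oplus M_{\rho+m} \quad \text{and} \quad d(m) = \dim M(m) \, . \]

\begin{thm} \label{inj}
Let $a \in V \setminus \C\vac$ be homogeneous and $\eps > 0$. Then there are a non-zero, finite-dimensional, commutative algebra $R$, a finite sum $x = \sum_n a_n \otimes f_n$ with $f_n \in R$ acting on $M \otimes R$, and an integer $s \geq 0$ such that for all $m \geq 0$
\begin{enumerate}[i)]
\item $x$ maps $M(m) \otimes R$ into $M(m+s) \otimes R$,
\item the kernel of $x$ on $M(m) \otimes R$ has dimension at most $\eps \, d(m+s) \dim R$.
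\end{enumerate}
\end{thm}
{\em Proof:}
Choose a positive odd integer $N$ and a vector $b$ as in Theorem \ref{partner}, and an integer $J \geq 2/\eps$. Let $R$, $f = \sum_n f_n z^n$, $\tilde{f} = \sum_n \tilde{f}_n z^n$ and $\eta$ be as in Proposition \ref{coeff}, with $\eps/(2J)$ in place of $\eps$. Then
\[ \dim \ker (\eta^J|_R) \leq J \dim \ker(\eta|_R) \leq \frac{\eps}{2} \dim R \, . \]
Define operators on $M \otimes R$ by
\[ x = \sum_n a_n \otimes f_n \, , \quad y = \sum_n b_n \otimes \tilde{f}_n \, . \]
Since $R$ is commutative, the commutator formula gives
\[ [x,y] = \sum_{l,n} \sum_{i \geq 0} \binom{l}{i} (a_i b)_{l+n-i} \otimes f_l \tilde{f}_n
         = \sum_{i \geq 0} \frac{1}{i!} \Res_z Y_M(a_i b, z) \otimes (\partial_z^i f) \tilde{f} \, . \]
The terms with $i < N$ vanish by the choice of $f$ and $\tilde{f}$, and those with $i > N$ by the choice of $b$. As $a_N b = \vac$ we are left with
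\[ [x,y] = 1 \otimes \eta \, , \]
and this operator commutes with $x$ and $y$.

The sums defining $x$ and $y$ are finite, so both operators raise weights by at most some $s_0 \geq 0$. Put $s = J s_0$. Then i) holds. Let $K$ be the kernel of $x$ on $M(m) \otimes R$. We have
\[ \dim \big( (1 \otimes \eta)^J K \big) \geq \dim K - \frac{\eps}{2} \, d(m) \dim R \, , \]
and $K + yK + \ldots + y^{J-1}K$ is contained in $M(m+s) \otimes R$. Proposition \ref{heis} now yields
\[ \dim K \leq \frac{1}{J} \, d(m+s) \dim R + \frac{\eps}{2} \, d(m) \dim R \leq \eps \, d(m+s) \dim R \, , \]
which is ii). \eop\\[-2mm]

We say that a linear automorphism $\phi$ of $M$ implements an automorphism $g$ of $V$ if
\[ \phi \, Y_M(v,z) \, \phi^{-1} = Y_M(gv,z) \]
for all $v \in V$. In this case $\phi$ commutes with $L_0$.

\begin{thm} \label{equi}
Let $V$ be a simple vertex operator algebra and $g \neq 1$ an automorphism of finite order. Let $M = \bigoplus_{m \geq 0} M_{\rho+m}$ be a non-zero $V$-module on which $g$ is implemented by a map $\phi$ of finite order. Suppose that $\sum_m \dim (M_{\rho+m}) q^m$ converges for $|q| < 1$. Then
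\[ \lim_{q \to 1^-} \frac{\tr_M \phi \, q^{L_0}}{\tr_M q^{L_0}} = 0 \, . \]
\end{thm}
{\em Proof:}
Let $a$ be a homogeneous eigenvector of $g$ with eigenvalue $\zeta \neq 1$. Then $a \notin \C\vac$. Let $\mu$ be a finite group of roots of unity containing $\zeta$ and the eigenvalues of $\phi$. For $\lambda \in \mu$ denote by $M^\lambda$ the $\lambda$-eigenspace of $\phi$ and put $d_\lambda(m) = \dim (M^\lambda \cap M(m))$.

Fix $\eps > 0$ and take $R$, $x$ and $s$ from Theorem \ref{inj}. The modes of $a$ map $M^\lambda$ to $M^{\zeta\lambda}$. Hence $x$ restricts to a map
\[ (M^\lambda \cap M(m)) \otimes R \to (M^{\zeta\lambda} \cap M(m+s)) \otimes R \, . \]
Comparing dimensions and dividing by $\dim R$ we get
\[ d_\lambda(m) \leq d_{\zeta\lambda}(m+s) + \eps \, d(m+s) \, . \]
For $0 < q < 1$ let
\[ F_\lambda(q) = \tr_{M^\lambda} q^{L_0 - \rho} = (1-q) \sum_{m \geq 0} d_\lambda(m) q^m \]
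and $F = \sum_\lambda F_\lambda$. We multiply the inequality by $(1-q)q^{m+s}$ and sum over $m \geq 0$. This gives
\[ q^s F_\lambda(q) \leq F_{\zeta\lambda}(q) + \eps F(q) \, . \]
The ratios $p_\lambda = F_\lambda/F$ lie between $0$ and $1$, so that
\[ p_\lambda(q) - p_{\zeta\lambda}(q) \leq \eps + 1 - q^s \, . \]
Letting first $q \to 1^-$ and then $\eps \to 0$ we see that each of the differences $p_\lambda - p_{\zeta\lambda}$ has upper limit at most $0$. There are finitely many of them and their sum is $0$. Hence they all tend to $0$. The quotient in the theorem is $\sum_\lambda \lambda p_\lambda$, and
\[ (\zeta - 1) \sum_{\lambda \in \mu} \lambda p_\lambda = \sum_{\lambda \in \mu} \zeta\lambda \, (p_\lambda - p_{\zeta\lambda}) \]
tends to $0$. Since $\zeta \neq 1$ the theorem follows. \eop\\[-2mm]

For a finite group $G$ of automorphisms of $V$ and an irreducible character $\chi$ of $G$ let $V_\chi$ be the multiplicity space of $\chi$ in $V$. It is a $V^G$-module. Following \cite{DJX} we define the quantum dimension $\qdim_{V^G} X$ of a $V^G$-module $X$ as the limit of $\tr_X q^{L_0} / \tr_{V^G} q^{L_0}$ for $q \to 1^-$.

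\begin{cor}
Let $V$ be a simple vertex operator algebra whose character converges for $|q| < 1$ and $G$ a finite group of automorphisms of $V$. Then
\[ \qdim_{V^G} V_\chi = \chi(1) \quad \text{and} \quad \qdim_{V^G} V = |G| \, . \]
\end{cor}
{\em Proof:}
We have $\tr_{V_\chi} q^{L_0} = |G|^{-1} \sum_{g \in G} \overline{\chi(g)} \tr_V g \, q^{L_0}$. By Theorem \ref{equi} the quotient of this sum by $\tr_V q^{L_0}$ tends to $\chi(1)/|G|$. Now compare with the trivial character. \eop\\[-2mm]

This removes the rationality and positivity assumptions from Theorem 6.3 in \cite{DJX}.

\section{Conformal weights of twisted modules}

In this section we prove Möller's conjectures and determine the optimal lower bound for the conformal weight of a twisted module in the holomorphic case.

\vspace*{2mm}
Let $V$ be a simple, rational, $C_2$-cofinite vertex operator algebra of central charge $c$. It has finitely many irreducible modules, and their conformal weights as well as $c$ are rational (\cite{DLM}, Theorem 11.3). We denote the smallest of these weights by $\rho_{\min}(V)$. For an irreducible twisted or untwisted module $M$ we put $\ch_M(\tau) = \tr_M q^{L_0 - c/24}$ with $q = e^{2\pi i \tau}$. If an automorphism of finite order is implemented on an irreducible module, then by Schur's lemma it is implemented by a map of finite order.

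We use the modular invariance theorems of Zhu \cite{Z} and Dong, Li and Mason \cite{DLM} in the following form.

\begin{thm} \label{modular}
Let $V$ be as above, $g$ an automorphism of finite order and $T$ an irreducible $g$-twisted $V$-module. Then $\ch_T$ converges on the upper half-plane and
\[ \ch_T(-1/\tau) = \sum_M \sigma_M \tr_M \phi_M \, q^{L_0 - c/24} \]
with constants $\sigma_M \in \C$. Here $M$ runs through the irreducible untwisted $V$-modules stable under $g$, and $\phi_M$ is a map of finite order implementing $g^{\pm 1}$ on $M$.
\end{thm}

The sign depends only on the convention for twisted modules and plays no role below. The statement follows from Theorems 5.4, 8.1 and 10.1 in \cite{DLM}. The last of these is applied to the untwisted sector only, so that $g$-rationality is not required. For $g = 1$ it is Zhu's theorem.

\begin{thm} \label{gap}
Let $V$ be a simple, rational, $C_2$-cofinite vertex operator algebra and $g \neq 1$ an automorphism of finite order. Then every irreducible $g$-twisted $V$-module $T$ satisfies
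\[ \re \rho(T) > \rho_{\min}(V) \, . \]
\end{thm}
{\em Proof:}
Let $y \to 0^+$ and put $E(y) = e^{-2\pi(\rho_{\min}(V) - c/24)/y}$. For an irreducible untwisted module $M$ the function $\ch_M(iy)$ is a linear combination of the functions $\ch_W(i/y)$, with $W$ irreducible and untwisted. Hence
\[ \ch_M(iy) = O(E(y)) \, . \]
By Theorem \ref{equi}, applied to $g^{\pm 1}$, each trace on the right-hand side of the formula in Theorem \ref{modular} is $o(\ch_M(iy))$ at $\tau = iy$. Therefore
\[ \ch_T(i/y) = o(E(y)) \, . \]
On the other hand the $q$-expansion of $\ch_T$ gives
\[ |\ch_T(i/y)| = e^{-2\pi(\re \rho(T) - c/24)/y} \big( \dim T_{\rho(T)} + o(1) \big) \]
with $\dim T_{\rho(T)} \geq 1$. So $e^{-2\pi(\re \rho(T) - \rho_{\min}(V))/y}$ tends to $0$, which is the assertion. \eop\\[-2mm]

A holomorphic vertex operator algebra is rational and is its own unique irreducible module. If it is $C_2$-cofinite, it has a unique irreducible $g$-twisted module $V(g)$, and $\rho(V(g))$ is rational \cite{DLM}. We thus obtain Conjectures 1.1 and 2.2 of \cite{Mo}.

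\begin{cor} \label{conj}
Let $V$ be a holomorphic, $C_2$-cofinite vertex operator algebra and $g \neq 1$ an automorphism of finite order. Then $\rho(V(g)) > \rho(V)$. In particular $\rho(V(g)) > 0$ if $V$ is of CFT-type.
\end{cor}

Now let $V$ be strongly rational and holomorphic and $g$ of order $n$. Then $n^2 \rho(V(g))$ is an integer (\cite{EMS}, Theorem 5.11, which does not assume positivity). Its residue modulo $n$ is called the type of $g$. In the next theorem we represent it by $t \in \{1, \ldots, n\}$, so that type $0$ corresponds to $t = n$.

\begin{thm} \label{sharp}
Let $V$ be a strongly rational, holomorphic vertex operator algebra and $g$ an automorphism of order $n \geq 2$ and type $t \in \{1, \ldots, n\}$. Then
\[ \rho(V(g)) \geq t/n^2 \, . \]
For every such $n$ and $t$ and every positive multiple $c$ of $8$ there is an example of central charge $c$ in which equality holds.
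\end{thm}
{\em Proof:}
By Corollary \ref{conj} the integer $n^2 \rho(V(g))$ is positive. It is congruent to $t$ modulo $n$, hence at least $t$.

For the examples realise $E_8$ as $D_8^+$ and let $L = E_8^{c/8}$. Write $2t - 1 = x_1^2 + x_2^2 + x_3^2 + x_4^2$ with integers $x_i$ and take
\[ \lambda = (1, x_1, x_2, x_3, x_4, 0, 0, 0) \in D_8 \]
in the first summand of $L$. Then $\lambda^2 = 2t$, and $\lambda$ has inner product $1$ with the root $(1,0,0,0,0,1,0,0)$. Hence the automorphism $g = \exp(-2\pi i \lambda_0/n)$ of the lattice vertex algebra $V_L$ has order $n$. Its twisted module has conformal weight
\[ \min_{\nu \in L} \frac{(\nu + \lambda/n)^2}{2} = \min_{\nu \in L} \Big( \frac{\nu^2}{2} + \frac{(\nu,\lambda)}{n} + \frac{t}{n^2} \Big) \]
(see \cite{Li}, Section 5). This shows that $g$ has type $t$, and $\nu = 0$ gives $\rho(V_L(g)) \leq t/n^2$. \eop

\section{Orbifolds}

In this section we show that positivity passes to fixed-point subalgebras. Then we state the orbifold construction without assumptions on the conformal weights, first for cyclic and then for arbitrary finite groups.

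\vspace*{2mm}
A strongly rational vertex operator algebra $V$ satisfies the positivity condition if all irreducible modules other than $V$ have positive conformal weight. We need the following known result.

\begin{thm} \label{regular}
Let $V$ be strongly rational and $G$ a finite group of automorphisms of $V$. Then $V^G$ is strongly rational, and every irreducible $V^G$-module is contained in an irreducible $g$-twisted $V$-module for some $g \in G$.
\end{thm}

The first statement is proved in \cite{Mi}, \cite{CM} for solvable $G$ and in \cite{R}, Theorem 1.4 in general. The second then follows from \cite{DRX}, Theorem 3.3.

\begin{thm} \label{descent}
Let $V$ be strongly rational and $G$ a finite group of automorphisms of $V$. Then $\rho_{\min}(V^G) = \rho_{\min}(V)$. Moreover $V^G$ satisfies the positivity condition if and only if $V$ does.
\end{thm}
{\em Proof:}
Let $X$ be an irreducible $V^G$-module, contained in the irreducible $g$-twisted module $T$. Then $\rho(X) \geq \re \rho(T) \geq \rho_{\min}(V)$, and by Theorem \ref{gap} the second inequality is strict unless $g = 1$. A $V$-module of conformal weight $\rho_{\min}(V)$ contains an irreducible $V^G$-module of the same conformal weight. This proves the first statement.

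Suppose $V$ satisfies the positivity condition and $\rho(X) \leq 0$. Then $g = 1$ and $T \cong V$. So $X$ contains the vacuum and $X = V^G$. Conversely suppose $V^G$ satisfies the positivity condition, and let $M$ be an irreducible $V$-module with $\rho(M) \leq 0$. Then $M$ contains a copy of $V^G$ and hence a non-zero vector annihilated by $L_{-1}$. Such a vector generates a module isomorphic to $V$ (\cite{LL}, Section 4.7), so that $M \cong V$. \eop\\[-2mm]

From now on $V$ is strongly rational and holomorphic. If $G = \langle g \rangle$ is cyclic of order $n$, then the irreducible $V^G$-modules $W^\gamma$ are indexed by an abelian group $D$ of order $n^2$, and their conformal weights modulo $1$ define a non-degenerate quadratic form $q_\Delta$ on $D$ (\cite{EMS}, Section 5).

\begin{thm} \label{cyclic}
Let $V$ be a strongly rational, holomorphic vertex operator algebra and $G = \langle g \rangle$ any cyclic group of automorphisms of finite order $n$. Then
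\begin{enumerate}[i)]
\item $\bigoplus_{\gamma \in D} W^\gamma$ is an abelian intertwining algebra with quadratic form $-q_\Delta$.
\item For every isotropic subgroup $I$ of $D$ the sum $\bigoplus_{\gamma \in I} W^\gamma$ is a strongly rational vertex operator algebra extending $V^G$. It is holomorphic if $I = I^\perp$.
\item If $g$ has type $0$, then for suitable actions of $G$ on the twisted modules
\[ V^{\orb(G)} = \bigoplus_{i \in \Z_n} V(g^i)^G \]
is a strongly rational, holomorphic vertex operator algebra extending $V^G$.
\end{enumerate}
\end{thm}
{\em Proof:}
Theorem 5.16 of \cite{EMS} and the discussion following it give these statements under the hypothesis that $V^G$ satisfies the positivity condition. This hypothesis holds by Theorem \ref{descent}. \eop\\[-2mm]

For general $G$ we use the modular tensor category $\Rep(V^G)$ of $V^G$-modules \cite{H}. An algebra in such a category is called connected if it contains the unit object exactly once, and étale if it is commutative and separable. A connected étale algebra is Lagrangian if it is its own only irreducible local module \cite{DMNO}. The next proposition collects known results and shows where positivity enters.

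\begin{prp} \label{ext}
Let $U$ be strongly rational and satisfy the positivity condition. Then the simple vertex operator algebras $W \supset U$ with the same conformal vector correspond to the connected étale algebras in $\Rep(U)$. They are all strongly rational, and $W$ is holomorphic if and only if the algebra is Lagrangian.
\end{prp}
{\em Proof:}
Under the positivity condition all non-zero objects of $\Rep(U)$ have positive categorical dimension (\cite{DJX}, Lemma 4.2 and \cite{DLN}, Proposition 3.11).

Let $W$ be a simple extension. It is a finite direct sum of irreducible $U$-modules. Hence it has no negative weights, and $W_0$ is spanned by the vacuum vectors of the copies of $U$. These are annihilated by $L_{-1}$. So their non-negative modes vanish, and they lie in $\C\vac$ as in the proof of Theorem \ref{partner}. Thus $W$ is of CFT-type. By \cite{HKL} it is a connected commutative algebra with trivial twist. Being simple and of non-zero dimension, it is separable \cite{KO} and strongly rational \cite{Mc2}.

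Conversely a connected étale algebra of non-zero dimension is a symmetric Frobenius algebra and therefore has trivial twist \cite{FRS}, \cite{FFRS}. By \cite{HKL} it defines a vertex operator algebra $W$ extending $U$. The modules over the algebra form a semisimple category, in which $W$ has only scalar endomorphisms. Hence $W$ is simple. Finally the modules of the vertex operator algebra $W$ are the local modules of the algebra \cite{HKL}, which gives the last statement. \eop\\[-2mm]

Let $G$ be a finite group of automorphisms of $V$. By Theorems \ref{regular} and \ref{descent} the algebra $V^G$ is strongly rational and satisfies the positivity condition. In this situation the following facts are known.
\begin{enumerate}[a)]
\item The modules over the algebra $V$ in $\Rep(V^G)$ form a fusion category with irreducible objects $V(g)$, $g \in G$. It is equivalent to the category $\Vect_G^\kappa$ of $G$-graded vector spaces with associativity given by a $3$-cocycle $\kappa$, whose class in $H^3(G,\C^*)$ is called the anomaly. The functor $X \mapsto V \boxtimes X$ lifts to a braided equivalence from $\Rep(V^G)$ to the Drinfeld centre of $\Vect_G^\kappa$ \cite{Ki}, \cite{Mc1}, \cite{DNR}.
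\item The Lagrangian algebras in this centre are the algebras $L(H,\psi)$, where $H$ is a subgroup of $G$ and $\psi$ a $2$-cochain on $H$ with $d\psi = \kappa|_H$. The graded vector space underlying $L(G,\psi)$ has dimension $1$ in each degree \cite{DS}.
\item The centraliser $C_G(g)$ acts projectively on $V(g)$, commuting with $V^G$. We have $V(g) = \bigoplus_\lambda \lambda \otimes V(g)_\lambda$, where $\lambda$ runs through the irreducible projective representations with the corresponding multiplier. If $g$ runs through representatives of the conjugacy classes, the $V(g)_\lambda$ form a complete list of inequivalent irreducible $V^G$-modules \cite{MT}, \cite{DRX}.
\end{enumerate}

\begin{thm} \label{finite}
Let $V$ be a strongly rational, holomorphic vertex operator algebra and $G$ any finite group of automorphisms of $V$. Then
\begin{enumerate}[i)]
\item Each $L(H,\psi)$ is a strongly rational, holomorphic vertex operator algebra extending $V^G$. Every holomorphic vertex operator algebra which contains $V^G$ and has the same conformal vector is of this form.
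\item Suppose the anomaly is trivial and $d\psi = \kappa$. Then the actions of the centralisers can be rescaled to linear actions such that $V^{\orb(G)} = L(G,\psi)$ decomposes as
\[ V^{\orb(G)} \cong \bigoplus_{[g]} V(g)^{C_G(g)} \, , \]
where the sum extends over the conjugacy classes of $G$.
\end{enumerate}
\end{thm}
{\em Proof:}
The first statement follows from Proposition \ref{ext}, applied to $U = V^G$, together with a) and b).

Let $L = L(G,\psi)$. By a) and b) the induced module $V \boxtimes L$ contains each $V(g)$ exactly once. Frobenius reciprocity gives $\dim \Hom_{V^G}(L, V(g)) = 1$. If $m_\lambda$ is the multiplicity of $V(g)_\lambda$ in $L$, then by c) this means
\[ \sum_\lambda m_\lambda \dim \lambda = 1 \, . \]
So exactly one $\lambda$ occurs, it occurs once and it is one-dimensional. Dividing the projective action of $C_G(g)$ by $\lambda$ we obtain a linear action with $V(g)^{C_G(g)} = V(g)_\lambda$. Summing over the conjugacy classes gives the decomposition. \eop\\[-2mm]

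The corresponding description of the local extensions of orbifolds of holomorphic conformal nets is due to Evans and Gannon \cite{EG}.

Our argument uses the eigenspaces of an automorphism. It does not decide whether the positivity condition passes to strongly rational conformal subalgebras which are not obtained by taking fixed points.

\end{document}
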